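# Minimal sets of holomorphic foliations on surfaces: simply connected leaves and a Bogomolov inequality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deroin and Dupont proved that in a surface of general type, a minimal set with a simply connected leaf and no transverse invariant measure is either an analytic Levi-flat hypersurface or has Hausdorff dimension greater than 3. We show that the second alternative never occurs, in any projective surface of nonnegative Kodaira dimension. We also show that the existence of any minimal set forces $N_{\mathcal F}^2\le 0$. Hence very general surfaces of degree at least 4 in $\mathbb P^3$ have no minimal sets, and neither does $\mathbb P^2$. Finally, $\mathbb P^2$ contains no closed $C^\infty$ Levi-flat hypersurface.

## 1. Introduction

A foliation $\mathcal F$ of a compact connected complex surface $S$ is given by a section $\alpha$ of $\Omega^1_S\otimes N$ with finite zero set $\operatorname{Sing}\mathcal F$. The line bundle $N$ is its normal bundle. A *minimal set* is a nonempty compact union of leaves, disjoint from $\operatorname{Sing}\mathcal F$, in which every leaf is dense.

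### Previous results

Deroin and Dupont [DD, Theorem 1.1 of the 2012 preprint] proved the following.

> Let $M$ be a minimal set in a surface of general type, with no transverse invariant measure and with a simply connected leaf. Then $\dim_H M>3$, unless $M$ is a real-analytic Levi-flat hypersurface. In the latter case the holonomy is non-discrete and Lebesgue ergodic.

Deroin, Dupont and Kleptsyn [DDK] later sharpened the underlying estimate to an exact formula for the dimension of the harmonic current. To my knowledge, neither alternative had been excluded.

Camacho, Lins Neto and Sad [CLS] asked whether foliations of projective space can have minimal sets. Brunella [B2] conjectured that ampleness of $N$ excludes them. In dimension at least 3, these problems were settled by Lins Neto [LN] and by Adachi and Brinkschulte [AB]. Siu [Siu] excluded smooth Levi-flat hypersurfaces in $\mathbb P^n$ for $n\ge3$. The corresponding problems for surfaces have remained open; see [Sh, CR]. Most recently, Corrêa and Reis [CR] excluded minimal sets for the Jouanolou foliations and for certain open sets of foliations.

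### New results

**Theorem 1.** *Let $S$ be a projective surface with $\kappa(S)\ge0$. Let $M\subset S$ be a minimal set with no transverse invariant measure and with a simply connected leaf. Then $M$ is a real-analytic Levi-flat hypersurface. In particular $\dim_HM=3$.*

The hypothesis $\kappa(S)\geq 0$ cannot be dropped. The suspension of a quasi-Fuchsian, non-Fuchsian group gives a fractal example in a ruled surface.

**Theorem 2.** *If a foliation of a compact Kähler surface has a minimal set, then $N^2\le0$.*

**Corollary 3.** *Every leaf of $\mathcal F$ accumulates at a singular point if $N$ is ample, or if $S$ is a simply connected projective surface of Picard number one. The latter class contains $\mathbb P^2$ and the very general surfaces of degree at least 4 in $\mathbb P^3$.*

Indeed, a leaf closure that misses $\operatorname{Sing}\mathcal F$ contains a minimal set. In the second case, $N^2\le0$ would make $N$ trivial, so $\alpha$ would be a nonzero holomorphic 1-form on a simply connected surface.

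**Theorem 4.** *Let $M$ be a closed connected $C^\infty$ Levi-flat hypersurface in a projective surface $S$. Suppose that the normal bundle of its Levi foliation has a smooth metric of positive curvature along the leaves. Then the Levi foliation extends to a holomorphic foliation of $S$, regular along $M$. Consequently $\mathbb P^2$ contains no closed $C^\infty$ Levi-flat hypersurface.*

I do not know whether the Levi-flat case of Theorem 1 actually occurs. Theorem 1 is proved in §§2–4, Theorem 2 in §5, and Theorem 4 in §6. Section 5 is independent of the others.

## 2. Convexity of the complement

The following lemma is a variant of convexity results in [B2, Ca].

**Lemma 2.1.** *Let $M\subset S$ be a nonempty compact union of leaves of a regular holomorphic foliation defined near $M$. Suppose that $N$ has a metric of positive curvature along the leaves of $M$.*

1. *The union $D$ of the compact curves disjoint from $M$ is a curve, possibly empty, with negative definite intersection matrix. Contracting $D$ turns each component of $S\setminus M$ into a normal Stein surface.*
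2. *Every germ of meromorphic function along $M$ extends meromorphically to $S$.*

*Proof.* Take a Hermitian metric on $S$ that induces the given metric on $N=TS/T\mathcal F$ along $M$. In a flow box $(z,t)$, the distance to a plaque $P=\{t=0\}\subset M$ satisfies
$$d_P^2=a(z)|t|^2+O(|t|^3),$$
where $\log a$ is strictly superharmonic. Thus $d_P^{-2}=e^{U+\epsilon}$, where $U=-\log a-\log|t|^2$ and $\epsilon$ is $O(|t|)$ in $C^2$ norm in the coordinates $(z,\log t)$. In these coordinates the form
$$i\partial\bar\partial U+i\partial U\wedge\bar\partial U=-i\partial\bar\partial\log a+i\Big(\partial\log a+\frac{dt}t\Big)\wedge\overline{\Big(\partial\log a+\frac{dt}t\Big)}$$
is uniformly positive definite. So $d_P^{-2}$ is strictly plurisubharmonic near $P$, off $P$, uniformly in $P$.

It follows that $d(\cdot,M)^{-2}=\sup_P d_P^{-2}$ is a continuous exhaustion of $S\setminus M$, strictly plurisubharmonic outside a compact set. Assertion 1 is then the Grauert–Narasimhan solution of the Levi problem [Na].

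A connected normal Stein surface has one end. On such a surface, a meromorphic function defined outside a compact set with connected complement extends meromorphically [MP]. This gives assertion 2. ∎

## 3. Proof of Theorem 1: the holonomy is projective

In §§3–4, $S$ and $M$ satisfy the hypotheses of Theorem 1. We use three known consequences of the absence of an invariant measure.

* The leaves of $M$ are hyperbolic, and their Poincaré metric is continuous on $M$ [Can].
* Some loop in a leaf of $M$ has hyperbolic holonomy. Moreover, $M$ carries a unique harmonic measure, and its Lyapunov exponent is negative [DK]. Thus the leafwise curvature of $N$ has positive integral against every harmonic measure. By Hahn–Banach, $N$ has a smooth metric of positive curvature along the leaves of $M$. We fix one.
* $M\ne S$. By [B1], a regular foliation of a projective surface with $\kappa\ge0$ is a fibration, transverse to an elliptic fibration, turbulent, linear on a torus, or transversely hyperbolic. Each of these has an invariant measure.

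Cover $M$ by finitely many flow boxes $U_j$, each relatively compact in a larger box. Let $\tau$ be the disjoint union of their transverse discs $\tau_j\Subset\mathbb C$, and put $\Lambda=M\cap\tau$. By minimality, $\Lambda$ is perfect and has empty interior.

We arrange that one of the discs, $\Delta$, carries a holonomy map $g(t)=\mu t$, with $0<|\mu|<1$ and $0\in\Lambda$. We use the following terms.

* $M$ is *projective* if every holonomy germ from a point of $\Lambda\cap\Delta$ into $\Delta$ is a Möbius map.
* A *symmetry* is an injective holomorphic map $\gamma:B\to\tau$, on a disc $B\subset\tau$ meeting $\Lambda$, with $\gamma^{-1}(\Lambda)=\Lambda\cap B$.
* $\Lambda$ is *rigid* if no sequence of non-identity symmetries on a common disc converges to the identity.

### 3.1. Symmetries

The first lemma uses the rescaling method of [Ce, LR].

**Lemma 3.1.** *If $\Lambda$ is not rigid, then it contains a segment, and $M$ is either projective or a real-analytic hypersurface.*

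*Proof.* Extend $\Lambda\cap\Delta$ to a closed set $\Lambda_\infty\subset\mathbb C$ with $\mu\Lambda_\infty=\Lambda_\infty$. Let $h_n\to\mathrm{id}$ be non-identity symmetries. The orbit of $0$ is dense in $\Lambda$, so after conjugation they are defined near $0$.

We may assume that $h_n(0)\ne0$. To see this, suppose that all $h_n$ fix $0$.

* If $h_n'(0)\ne1$ infinitely often, use instead the symmetries $t\mapsto h_n'(0)t=\lim_k\mu^{-k}h_n(\mu^kt)$.
* Otherwise, fix one $h_n$ tangent to the identity and use the sequence $\mu^{-k}h_n(\mu^kt)$.

In both cases the new sequence tends to the identity and eventually moves any given small $t\ne0$. Take such a $t$ in the orbit of $0$ and conjugate again.

Now choose $k_n\to\infty$ with $|\mu|<|\mu^{-k_n}h_n(0)|\le1$. A subsequence of $\mu^{-k_n}h_n(\mu^{k_n}t)$ converges to a nontrivial translation preserving $\Lambda_\infty$. The group of all such translations is closed and stable under multiplication by $\mu$, so it contains a real line. After a rotation, $\Lambda_\infty=\mathbb R+iK$, where $K\subset\mathbb R$ is closed and nowhere dense.

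If $K$ has an isolated point, then $M$ is a real-analytic hypersurface near one point, and hence everywhere by minimality.

Otherwise, a holonomy germ $h$ between points of $\Lambda\cap\Delta$ sends an accumulating family of horizontal segments to horizontal segments. The harmonic function $\operatorname{Im}h'$ vanishes on this family, so it vanishes identically. Thus $h$ is affine. ∎

The next lemma adapts the classical area estimate for Poincaré series.

**Lemma 3.2.** *Suppose that $\Lambda$ is rigid, and let $B=D(t_0,r)\subset\tau$ with $t_0\in\Lambda$. Summing over all symmetries $\gamma:B\to\tau$, we have $\sum|\gamma'(t_0)|^2<\infty$. If $\Lambda$ is a nowhere dense subset of the real axis in each $\tau_j$, then $\sum|\gamma'(t_0)|<\infty$.*

*Proof.* Let $\varepsilon$ be a small absolute constant. Choose a disc $B'$ with $2B'\subset D(t_0,\varepsilon r)\setminus\Lambda$. By Koebe's theorems,
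$$\operatorname{dist}(x,\Lambda)\asymp|\gamma'(t_0)|\qquad\text{for }x\in\gamma(B').$$
So the symmetries $\gamma$ for which $\gamma(B')$ contains a given point $x$ have uniformly comparable derivatives at $t_0$.

Among them, choose $\gamma_1$ whose derivative is at least half the supremum in modulus. By Koebe again, each $\gamma_1^{-1}\gamma$ is a symmetry $D(t_0,\varepsilon r)\to D(t_0,r/2)$. Its derivative at $t_0$ is bounded below independently of $x$.

There are only finitely many symmetries with these two properties. Otherwise, distinct ones $h_n$ would converge to a univalent map, and $h_n^{-1}h_{n+1}\to\mathrm{id}$ would contradict rigidity.

Hence the sets $\gamma(B')$ have bounded overlap, and summing their areas proves the first claim. In the real case, the symmetries preserve $\mathbb R$ because $\Lambda$ is perfect. We then centre $B'$ on $\mathbb R$ and sum the lengths of the intervals $\gamma(B'\cap\mathbb R)$. ∎

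### 3.2. A conformal metric on the leaf

Identify the simply connected leaf $L$ with the unit disc, so that the origin is a point $t_0\in\Lambda$. Let $ds$ and $dA$ denote hyperbolic length and area. Let $\rho(z)$ be the norm of the derivative of the holonomy from $0$ to $z$. Then
$$|d\log\rho|\le C,\qquad \Delta_{\rm hyp}\log\rho\le-\varepsilon_0<0. \tag{1}$$

Write $\ell$ and $d_\rho$ for length and distance in the metric $\rho\,ds$. By (1), $\rho$ is Lipschitz for $d_\rho$, so it is bounded on each ball $B_R=\{d_\rho(0,\cdot)\le R\}$. Put
$$E_R=\{\xi\in S^1:\ell([0,\xi))\le R\}.$$

**Lemma 3.3.**

* (a) *$\bigcup_RE_R$ has full measure in $S^1$.*
* (b) *It is impossible that $\rho(r\xi)=o(1-r)$ as $r\to1$ for almost every $\xi$.*
* (c) *If $\Lambda$ is rigid, then $\int_{B_R}\rho^2\,dA<\infty$ for all $R$.*
* (d) *$\Lambda$ cannot be a nowhere dense subset of the real axis in each $\tau_j$.*

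*Proof.* (a) Let $\beta_s$ be Brownian motion with generator $\Delta_{\rm hyp}$, started at $0$. By (1) and Itô's formula, $\log\rho(\beta_s)\le-\varepsilon_0s+o(s)$ almost surely. The path converges to a uniformly distributed point $\xi$, and $\beta_s$ lies within $o(s)$ of the point at distance $s$ on $[0,\xi)$ (see [DD, §6.3 of the preprint]). So $\rho$ decays exponentially along almost every radius.

(b) Since $\kappa(S)\ge0$, some $mK_S$ with $m\geq1$ has a nonzero section. Along $L$, write it as $G(z)(dz\wedge dt)^m$, where $dt$ is a holonomy-invariant conormal field. The function $G$ is holomorphic. It is not identically zero, since $L$ lies in no algebraic curve. Boundedness of the section gives
$$|G(z)|\le C\big(\rho(z)/(1-|z|)\big)^m.$$
If the stated decay held, then by (1) $G$ would have nontangential limit $0$ almost everywhere. This contradicts the Luzin–Privalov theorem.

(c) Cut a path from $0$ of $\rho$-length at most $R+1$ into pieces of a fixed small hyperbolic length. Its holonomy is then a composition of maps that are defined on discs of uniform size and have uniformly bounded $|h''/h'|$. The moduli of the derivatives at $t_0$ of the partial compositions have sum at most $C(R+1)$.

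Schwartz's distortion induction therefore applies. On a disc $D(t_0,c/(R+1))$, all partial compositions are defined and injective, with distortion at most 2.

Thus $B_R$ is covered by the plaques through points $\gamma(t_0)$, where the $\gamma$ are symmetries on one fixed disc. These plaques have bounded area, and $\rho\asymp|\gamma'(t_0)|$ on each. Now apply Lemma 3.2.

(d) Such a $\Lambda$ is rigid by Lemma 3.1. The proof of (c), with the second part of Lemma 3.2, gives $\int_{B_R}\rho\,dA<\infty$. By Fubini and (a),
$$\int_0^1\rho(r\xi)(1-r)^{-2}\,dr<\infty$$
for almost every $\xi$. With (1), this yields $\rho(r\xi)=o(1-r)$, contradicting (b). ∎

### 3.3. The Schwarzian at infinity

The use of limits of Schwarzian derivatives to produce a projective structure comes from groups acting on the circle; see [FK]. Here we combine it with a length–area argument on the leaf.

**Proposition 3.4.** *If $\Lambda$ is rigid, then $M$ is projective.*

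*Proof.* Let $\mathcal S$ denote the Schwarzian derivative. For $z\in L\cap U_j$, let $\gamma_{z,j}$ be the holonomy germ from $t_0$ to $\tau_j$ along a path from $0$ to $z$. Using a smooth partition of unity near $M$ subordinate to the boxes, set
$$Q(z)=\sum_j\chi_j(z)\,\mathcal S\gamma_{z,j}(t_0).$$
The chain rule for $\mathcal S$ gives
$$Q(z)=\mathcal S\gamma_{z,j}(t_0)+O(\rho(z)^2),\qquad |dQ|\le C\rho^2. \tag{2}$$
Hence $Q$ has a radial limit $Q(\xi)$ at each $\xi\in\bigcup_R E_R$.

**Step 1.** *For each $R$ there is a finite, purely atomic measure $m_R$ on $S^1$ such that*
$$|Q(\xi)-Q(\xi')|\le C\,m_R(I)^2 \tag{3}$$
*for every arc $I$ with endpoints $\xi,\xi'\in E_R$.*

Choose a smooth function $f$ on $L$ with $|f-d_\rho(0,\cdot)|\le1$ and $|df|\le2\rho$. By Lemma 3.3(c), the coarea formula and Sard's theorem, there is a regular value $s\in(R+1,R+2)$ with $\ell(\{f=s\})<\infty$.

Put $W=\{f\le s\}$. This set has finite $\rho$-area, $\rho$ is bounded on it, and its interior contains the radii to all points of $E_R$. The components of $\partial W$ are circles and properly embedded lines.

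A line $c$ has infinite hyperbolic length, so (1) gives $\sup_c\rho\le C\ell(c)$. Therefore
$$\int_c|dQ|\le C\ell(c)^2. \tag{4}$$
Choose a point $z_c$ on each line $c$, and put $m_R=\sum_c\ell(c)\,\delta_{z_c/|z_c|}$.

Since $W$ has finite $\rho$-area, there are circles $C_n=\{|z|=r_n\}$ transverse to $\partial W$, with $r_n\to1$ and $\int_{C_n\cap W}\rho^2ds\to0$.

Intersect $W$ with the sector over $I$ of radius $r_n$, and take the component containing the two bounding radii. Its boundary contains a simple path from $r_n\xi$ to $r_n\xi'$. This path consists of arcs of $C_n\cap W$ and arcs of components of $\partial W$ that meet $C_n$. We bound the variation of $Q$ along it.

* The arcs of $C_n\cap W$ contribute $o(1)$.
* The compact components of $\partial W$ contribute $o(1)$. Indeed, $\int_{\partial W}\rho^2ds<\infty$, and each of them meets only finitely many $C_n$.
* A line that meets the sector cannot cross the two full radii, so $z_c/|z_c|\in I$. By (4), the lines contribute at most $Cm_R(I)^2$.

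Letting $n\to\infty$ proves (3).

From now on, suppose that $M$ is not projective.

**Step 2.** *There are constants $a,c,C>0$ with the following property. From every $z\in L$ start three geodesic rays along which $\rho\le Ce^{-as}\rho(z)$ at distance $s$, and the limits of $Q$ along them differ pairwise by at least $c\rho(z)^2$.*

Since $\Lambda$ is perfect, some holonomy germ $h$ into $\Delta$ has $\mathcal Sh(t_1)\ne0$ at a point $t_1\in\Lambda\cap\Delta$. Let $k$ be a holonomy germ sending $0$ close to $t_1$, and put $k_n=kg^n$. For large $n$, the numbers
$$\mathcal S(hk_n)(t_1)-\mathcal Sk_n(t_1)=\mathcal Sh(k_n(t_1))\,k_n'(t_1)^2$$
are nonzero, and they tend to $0$. So the Schwarzians at $t_1$ of holonomy germs into $\Delta$ take infinitely many values. Choose three such germs $h_1,h_2,h_3$ whose Schwarzians are uniformly separated on a small disc $V\ni t_1$.

By minimality and compactness, any $z\in L$ is joined to a point $t\in V$ by a leafwise path of bounded length. Continue along the path defining $h_j$, and then along the path defining $g$ infinitely often.

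Along the resulting path, suitably parametrized with bounded speed, $\rho\asymp|\mu|^s\rho(z)$. By (1), the path is a uniform quasi-geodesic. It therefore lies within bounded distance of a geodesic ray from $z$, along which $\rho$ decays as claimed.

Let $\gamma$ be the holonomy from $t_0$ to $t$. By (2), the limit of $Q$ along the path, and hence along the ray, is
$$\mathcal S\gamma(t_0)+\mathcal Sh_j(t)\,\gamma'(t_0)^2.$$
Since $|\gamma'(t_0)|\asymp\rho(z)$, Step 2 follows.

**Step 3.** If two of the rays are within distance 1 at time $T$, then by (2) their limits differ by at most $Ce^{-2aT}\rho(z)^2$. So the angles between the three rays are bounded below. At least two of them therefore make an angle bounded below with the segment from $z$ to $0$. Call their endpoints $\xi_1,\xi_2$.

Take $z=r\xi$ with $\xi\in E_R$. The broken geodesic $[0,z]\cup[z,\xi_j)$ lies within bounded distance of the radius $[0,\xi_j)$. Hence $|\xi_j-\xi|\le C(1-r)$, and $\xi_j\in E_{R'}$ for some $R'$ depending only on $R$. Steps 1 and 2 give
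$$\rho(r\xi)\le C\,m_{R'}\big(\{\zeta:|\zeta-\xi|\le C(1-r)\}\big).$$
A singular measure has derivative zero Lebesgue almost everywhere. So $\rho(r\xi)=o(1-r)$ for almost every $\xi\in E_R$, for every $R$. This contradicts Lemma 3.3(a) and (b). ∎

## 4. End of the proof of Theorem 1

Suppose that $M$ is not a real-analytic hypersurface. By Lemma 3.1 and Proposition 3.4, $M$ is projective. Transporting the coordinate of $\Delta$ along the leaves gives submersive first integrals $t$ near $M$, well defined up to Möbius maps.

**Extension of the projective structure.** Choose a rational vector field $V$ generically transverse to $\mathcal F$, and write
$$\{t\}=\frac{V^3t}{Vt}-\frac32\Big(\frac{V^2t}{Vt}\Big)^2.$$
Then $\sigma=\{t\}$ is a well-defined meromorphic function near $M$. It extends to $S$ by Lemma 2.1.

For any local submersive first integral $s$, put $q=(\sigma-\{s\})/(Vs)^2$. The condition $dq\wedge ds=0$ is independent of $s$. It holds near $M$, hence throughout $S\setminus\operatorname{Sing}\mathcal F$. The poles of $q$ form a curve that misses $M$, so they lie in $D$.

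Solving $\mathcal S\phi=q$ gives a regular transverse projective structure on $S^\circ=S\setminus(D\cup\operatorname{Sing}\mathcal F)$. Let $\operatorname{dev}$ be its developing map and $\Gamma\subset \mathrm{PSL}_2(\mathbb C)$ its monodromy group. The group $\Gamma$ contains a conjugate of $g$.

**Finite covers.** We may replace $S^\circ$ by a finite étale cover, $S$ by a smooth compactification of that cover mapping to $S$, and $M$ by a minimal subset $\widetilde M$ of its preimage.

Indeed, the cardinality of the fibres of $\widetilde M\to M$ is upper semicontinuous and constant along leaves, hence constant. So $\widetilde M\to M$ is a covering, and all our assumptions persist.

By Selberg's lemma, we may thus assume that $\Gamma$ is torsion-free, lifts to $\mathrm{SL}_2(\mathbb C)$, and has connected Zariski closure.

We use the theorem of Corlette–Simpson [CS], as completed in [LPT, Theorem A]:

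> A Zariski dense representation of the fundamental group of a quasiprojective manifold in $\mathrm{SL}_2(\mathbb C)$ projectively factors either through a morphism to an orbicurve, or through a tautological representation of a polydisk Shimura orbifold.

In the Shimura case the image preserves a nondegenerate Hermitian form, which must be indefinite here because $|\mu|\neq1$. If $\Gamma$ is not Zariski dense, its connected closure is solvable and fixes a point of $\mathbb P^1$. So there are three cases.

**Case 1: $\Gamma$ fixes $\infty$.** The closed invariant curve $\{\operatorname{dev}=\infty\}\subset S^\circ$ misses $M$ by minimality. By Remmert–Stein, its closure after contracting $D$ is a compact curve in a Stein space. It is therefore empty.

Thus $d(\operatorname{dev})$ defines a flat connection on $N|_{S^\circ}$, and $c_1(N)$ is a real combination of components of $D$. By the $\partial\bar\partial$-lemma, $N$ has a metric that is flat near $M$. The logarithm of its ratio to our positively curved metric is strictly subharmonic along the leaves of the compact set $M$. This is impossible.

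**Case 2: $\Gamma$ preserves $\mathbb{RP}^1$.** The fixed points of a loxodromic element of $\Gamma$ lie on this circle. By minimality, $M\subset\{\operatorname{dev}\in\mathbb{RP}^1\}$. So we can choose the flow boxes with $\Lambda$ contained in the real axis. As $M$ is not a hypersurface, $\Lambda$ is nowhere dense in that axis. This contradicts Lemma 3.3(d).

**Case 3: the monodromy factors through a morphism $p:S^\circ\to C$ to a smooth curve.** Orbifold points can be ignored because $\Gamma$ is torsion-free.

The map $p$ is nonconstant on each leaf of $M$, so $p(M)$ is both open and compact. Hence $C$ is compact, and its genus is at least 2 since $\Gamma$ is nonabelian. So $p$ extends to $S$. After Stein factorization, its fibres are connected.

Let $Z\to C$ be the flat $\mathbb P^1$-bundle with this monodromy. The holomorphic map $f=(p,\operatorname{dev}):S^\circ\to Z$ is rational by Lemma 2.1. After blowing up points outside $M$, it is a morphism $S\to Z$. Near each point of $M$ it has the form
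$$f(z,t)=(F(z,t),t),\qquad F(\cdot,t)\text{ nonconstant}. \tag{5}$$
Put $M_Z=f(M)$.

*Claim: $f^{-1}(M_Z)=M$.* Let $n(y)$ count the points of $M\cap f^{-1}(y)$ with their local degrees. By (5) and compactness, $n$ is upper semicontinuous and constant along horizontal leaves. So $M_Z$ is a minimal set and $n$ is constant on it.

Constancy of $n$ means that $M$ is open in $f^{-1}(M_Z)$. Hence $E=f^{-1}(M_Z)\setminus M$ is compact. It is locally a union of level curves of $t\circ f$, so the maximum principle on the Stein contraction gives $E\subset D$.

On the other hand, $t\circ f$ is an open map and $M_Z$ has perfect transversals. So infinitely many distinct level curves in $E$ would accumulate at any point of $E$. Thus $E=\emptyset$, proving the claim.

By (5) and compactness, $f$ restricts to a finite branched covering $L\to L'$ onto a leaf of $Z$. Since $L$ is a disc, $L'$ is noncompact with finite fundamental group. It also covers $C$, so it is a disc. Thus $f|_L$ is a finite Blaschke product and has finitely many critical points.

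If the ramification curve $\{\partial_zF=0\}$ met $M$, then by Hurwitz's theorem it would meet all nearby plaques. This would give infinitely many critical points on $L$. So the ramification curve misses $M$.

By the claim, the branch curve of $f$ misses $M_Z$, and its preimage misses $M$. By Lemma 2.1(1), each component of the branch curve has negative self-intersection.

A $\mathbb P^1$-bundle over a curve has at most one irreducible curve of negative self-intersection, and that curve is a section. So the general fibre of $p$ is a connected cover of $\mathbb P^1$ with at most one branch point. It is therefore rational, contradicting $\kappa(S)\ge0$.

All three cases are impossible. Hence $M$ is a real-analytic hypersurface, and it is Levi-flat because it is a union of leaves. ∎

## 5. Proof of Theorem 2

Let $(S,\omega)$ be compact Kähler, and let $M$ be a minimal set. If $M=S$, then $N^2=0$ by Bott's vanishing theorem. If $M$ is a compact leaf $C$, then $N\cdot C=C^2=0$, and the Hodge index theorem gives $N^2\le0$. So we may assume that $M$ has perfect transversals and that $X=S\setminus M$ is nonempty.

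A Hermitian metric $h$ on $N$, locally written $e^\varphi$, defines global forms
$$\Theta=i\partial\bar\partial\varphi,\qquad v=e^\varphi\,i\alpha\wedge\bar\alpha,\qquad P(h)=\Theta^2-2i\partial\bar\partial v.$$
In a flow box we use the frame in which $\alpha=dt$. Since $v^2=0$,
$$P(h)=(\Theta-v)^2-2\,i\partial\varphi\wedge\bar\partial\varphi\wedge v. \tag{6}$$
A real $(1,1)$-form of trace zero on a Hermitian surface has nonpositive square. So $P(h)\le0$ whenever $\Theta-v$ has trace zero.

This is the computation behind Simpson's Bogomolov inequality [Si], applied to the Higgs bundle $N^{-1/2}\oplus N^{1/2}$ with Higgs field $\alpha$. We shall solve the trace-zero equation on $X$, using the transverse Poincaré metric as boundary condition at $M$.

We repeatedly use Gaffney's theorem [Ga]: on a complete oriented Riemannian 4-manifold, $\int d\beta=0$ if the 3-form $\beta$ and its differential are both integrable.

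### 5.1. Comparing Poincaré metrics

We normalize Poincaré area forms $e^\varphi i\,dt\wedge d\bar t$ so that they equal $i\partial\bar\partial\varphi$. On a disconnected open set they are taken componentwise.

**Lemma 5.1.** *Let $\tau'\subset\tau$ be bounded plane domains, and let $\Lambda$ be closed in $\tau$. Let $\nu,\nu'$ be the Poincaré forms of $\tau\setminus\Lambda$ and $\tau'\setminus\Lambda$, and put $u=\log(\nu'/\nu)\ge0$. Then $u$ and $|du|_{\nu'}$ tend to $0$ at each point of $\Lambda\cap\tau'$. Moreover, for every compact $K\subset\tau'$,*
$$\int_{K\setminus\Lambda}\big(u+|du|_{\nu'}^2\big)\,\nu'<\infty.$$

*Proof.* Let $\lambda\in\Lambda\cap\tau'$. Both metrics dominate the complete Poincaré metric of $\tau\setminus\{\lambda\}$. So their balls of any fixed radius about $t$ shrink to $\lambda$ as $t\to\lambda$.

In particular, a universal covering $\mathbb D\to\tau\setminus\Lambda$ centred at $t$ maps a disc of radius tending to 1 into $\tau'\setminus\Lambda$. The Schwarz lemma gives $u(t)\to0$.

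Next,
$$i\partial\bar\partial u=\nu'-\nu=(1-e^{-u})\nu'.$$
Interior gradient estimates on unit balls in the universal cover give $|du|_{\nu'}\to0$.

Extend $u$ by zero on $\Lambda$. The functions $u$ and $u^2$ are continuous, nonnegative, subharmonic off $\Lambda$, and zero on $\Lambda$. They are therefore subharmonic on all of $\tau'$. Their Riesz measures are finite on $K$, and off $\Lambda$ they dominate $(1-e^{-u})\nu'$ and $2i\partial u\wedge\bar\partial u$ respectively. Since $u$ is bounded on $K$, the integral is finite. ∎

### 5.2. A model metric

Cover $M$ by finitely many flow boxes $U_j=\mathbb D\times\tau_j$, with $M\cap U_j=\mathbb D\times\Lambda_j$. The Poincaré metric of $\tau_j\setminus\Lambda_j$ defines a metric $h_j$ on $N$ over $U_j\setminus M$.

Let $h_*$ be a smooth metric on $N$ over $S$. Take a smooth partition of unity on $S$ with $\operatorname{supp}\chi_j\Subset U_j$ and $\operatorname{supp}\chi_*\Subset X$. On $X$, set
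$$h_0=h_*^{\chi_*}\prod_jh_j^{\chi_j}.$$
Denote the associated forms by $\Theta_0,v_0$, and put $\eta_0=\Theta_0-v_0$.

Around any point of $M$, take a sufficiently small flow box $(z,t)$, and let $\nu$ be its own transverse Poincaré form. In this box,
$$v_0=e^w\nu,\qquad \Theta_0=\nu+i\partial\bar\partial w,\qquad w=-\sum_j\chi_j\,u_j(t),$$
where the $u_j$ are as in Lemma 5.1.

Put $u=\sum u_j$ and $\delta=u+\sum|du_j|_\nu$. Work in a relatively compact sub-box, with the metric $i\,dz\wedge d\bar z+\nu$. Smooth forms on $S$ are bounded for this metric. Lemma 5.1 gives
$$u\in L^1,\qquad\delta\in L^2,\qquad\delta\to0\text{ at }M.$$

All derivatives of $w$ along the leaves are $O(u)$, while $dw$ and $i\partial\bar\partial w$ are $O(\delta)$. Wedging with $\nu$ retains only derivatives along the leaves. Therefore
$$\eta_0=O(\delta),\qquad\bar\partial v_0=O(u),\qquad i\partial\bar\partial v_0=O(u),\qquad\Theta_0^2=O(u+\delta^2). \tag{7}$$

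For a large constant $A$, it follows that
$$\omega_X=A\omega+\Theta_0$$
is a Kähler form on $X$ comparable to $\omega+v_0$. It is complete, since a path converging to a point of $M$ has infinite transverse Poincaré length. From now on, norms, traces and volumes refer to $\omega_X$.

**Lemma 5.2.** *Every component $Y$ of $X$ has infinite volume.*

*Proof.* In some small box, $Y$ contains $\mathbb D\times\Omega$, where $\Omega$ is a component of $\tau\setminus\Lambda$ having a boundary point $\lambda\in\Lambda$. It suffices to show that $\Omega\cap B$ has infinite Poincaré area, where $B$ is a small disc about $\lambda$.

Suppose not. As $t\to\lambda$ in $\Omega$, the unit hyperbolic ball about $t$ shrinks to $\lambda$, so its area tends to $0$. Hence the injectivity radius tends to $0$, and $B$ contains an essential Jordan curve of $\Omega$.

The part of $\Omega$ inside this curve is noncompact and has finite area, so its ends are cusps. A cusp corresponds to an isolated point of $\Lambda$. But $\Lambda$ is perfect. ∎

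**Lemma 5.3.** *The form $P(h_0)$ is integrable, and $\int_XP(h_0)=4\pi^2N^2$.*

*Proof.* Integrability follows from (7). By (7) and Gaffney's theorem, $\int_Xi\partial\bar\partial v_0=0$. It remains to compute $\int_X\Theta_0^2$.

Following Bott, call a connection on $N$ *basic* if, in the frame $\partial_t$ of each flow box, its connection form is a function times $dt$. Basic connections can be glued by partitions of unity, and their curvature has square zero.

Let $\theta_0=\partial\varphi_0$ be the Chern connection form of $h_0$ in these frames. Choose a smooth complex-linear projection $\pi:TS\to T\mathcal F$ near $M$, and a cutoff $\zeta$ supported there and equal to 1 near $M$. Then
$$b=\zeta\,\theta_0\circ\pi$$
is a global 1-form on $X$, because the transition functions of the frames are constant on plaques.

Near $M$, the form $b=\partial w\circ\pi$ is a combination of the $u_j$ whose coefficients are smooth forms on $S$. So $b=O(u)$ and $db=O(\delta)$.

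The connection $\theta_0-b$ is basic on the part of $X$ where $\zeta=1$. Within that region, glue it to a smooth basic connection defined on a neighbourhood of $M$. This gives a smooth connection on $N$ over all of $S$. The square of its curvature equals $(d\theta_0-db)^2$ on $X$ and vanishes near $M$.

Since $\Theta_0=-i\,d\theta_0$, Chern–Weil theory gives
$$4\pi^2N^2=\int_X(\Theta_0+i\,db)^2=\int_X\Theta_0^2+\int_Xd\big(ib\wedge(2\Theta_0+i\,db)\big).$$
The last 3-form is $O(u)$, hence integrable. Its differential is a difference of integrable forms. By Gaffney's theorem on each component of $X$, the last integral is zero. ∎

### 5.3. Solving the equation

Fix a component $Y$ of $X$. Put
$$a=\operatorname{tr}v_0,\qquad f=\operatorname{tr}\eta_0,\qquad\Delta=\operatorname{tr}i\partial\bar\partial.$$
The function $a\ge0$ is bounded, and $f\in L^2$. By (7), there are a compact set $K\subset Y$ and a constant $a_0>0$ such that
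$$a\ge a_0\quad\text{and}\quad|f|\le a/4\qquad\text{on }Y\setminus K. \tag{8}$$
For $h=e^\psi h_0$, the equation $\operatorname{tr}(\Theta-v)=0$ reads
$$\Delta\psi=a(e^\psi-1)-f. \tag{9}$$

**Lemma 5.4.** *Equation (9) has a bounded smooth solution on $Y$ with $\psi,\ d\psi,\ i\partial\bar\partial\psi\in L^2$.*

*Proof.* Let $k=\int_K|f|$. By Lemma 5.2, there is a connected, relatively compact smooth domain $K'\supset K$ with $A':=\int_{K'}a>8k$.

Exhaust $Y$ by smooth relatively compact domains containing $K'$. On each of them, solve (9) with zero boundary values. This is possible by sub- and supersolutions, since the right side is nondecreasing in $\psi$. We estimate these solutions uniformly.

Put $B(s)=s(e^s-1)$, and note that $B(s)\ge\frac12\min(|s|,s^2)$. Multiplying (9) by $\psi$ and integrating gives
$$\int|\partial\psi|^2+\int aB(\psi)=\int f\psi.$$
Off $K$, (8) gives $|f\psi|\le\frac12aB(\psi)+f^2/a_0$, as one checks separately for $|\psi|\ge1$ and $|\psi|\le1$.

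Let $m$ be the mean of $\psi$ on $K'$ with weight $a$. The Poincaré inequality and the bound on $B$ give
$$\int_K|f\psi|\le k|m|+C\|\partial\psi\|_2,\qquad\int aB(\psi)\ge\frac{A'}2(|m|-1).$$
In particular $k|m|\le k+\frac14\int aB(\psi)$. Combining these estimates,
$$\|\partial\psi\|_2^2+\frac14\int aB(\psi)\le C+C\|\partial\psi\|_2.$$
So $\|\partial\psi\|_2$, $\int aB(\psi)$ and $m$ are uniformly bounded. The solutions are therefore bounded in $W^{1,2}_{\rm loc}$.

Since $\Delta\psi\ge-a-f$, they are locally uniformly bounded above. The right side of (9) is then locally bounded, and elliptic estimates give local bounds of every order.

By (8) and the maximum principle, $|\psi|\le\max(1,\sup_K|\psi|)$ everywhere. A subsequence thus converges to a bounded solution on $Y$ with $d\psi\in L^2$ and $aB(\psi)\in L^1$. Hence $\psi\in L^2$, and $\Delta\psi\in L^2$ by (9).

Finally, put $H=i\partial\bar\partial\psi$. Pointwise, $H\wedge H=((\Delta\psi)^2-|H|^2)\,dV$. For a compactly supported function $\chi$, Stokes' theorem gives
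$$\int\chi^2H\wedge H=-\int2\chi\,d\chi\wedge i\bar\partial\psi\wedge H.$$
It follows that
$$\int\chi^2|H|^2\le2\int\chi^2(\Delta\psi)^2+C\int|d\chi|^2|d\psi|^2.$$
By completeness, we can let $\chi\to1$ with $|d\chi|\le1$. Thus $H\in L^2$. ∎

### 5.4. Conclusion

Let $h=e^\psi h_0$ on $Y$. By (6) and (9), $P(h)\le0$ away from $\operatorname{Sing}\mathcal F$, and hence everywhere by continuity. By (6), (7) and Lemma 5.4, $P(h)$ is integrable.

A direct calculation gives $P(h)-P(h_0)=d\beta$, where
$$\begin{aligned}
\beta&=i\bar\partial\psi\wedge(2\Theta_0+i\partial\bar\partial\psi)-2i\bar\partial\big((e^\psi-1)v_0\big)\\
&=i\bar\partial\psi\wedge\big(2\eta_0-2(e^\psi-1)v_0+i\partial\bar\partial\psi\big)-2i(e^\psi-1)\,\bar\partial v_0 .
\end{aligned}$$
Every term in the second line is a product of two $L^2$ factors, so $\beta\in L^1$. Gaffney's theorem gives
$$\int_YP(h_0)=\int_YP(h)\le0.$$
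Summing over the components $Y$ and applying Lemma 5.3, we obtain $N^2\le0$. ∎

## 6. Proof of Theorem 4

The next proposition is a laminated analogue of the classical convergence of formal functions along a compact curve with positive normal bundle.

**Proposition 6.1.** *Let $M$ be as in Theorem 4. Every $C^\infty$ leafwise holomorphic map $G$ from $M$ to a complex manifold extends holomorphically to a neighbourhood of $M$.*

*Proof.* In holomorphic coordinates $(z,w)$ on $S$, a smooth leafwise holomorphic function $F$ on $M$ has a unique expression
$$dF=D_zF\,dz+D_wF\,dw.$$
The operators $D_z,D_w$ commute, preserve this class of functions, and obey the chain rule. So $G$ has a formal holomorphic Taylor series at each point of $M$. We show that these series converge uniformly.

**Charts.** There are constants $c>0$, $0<\theta<1$ and charts $\chi_p(z,w)$ of $S$, for $p\in M$, with the following properties.

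* They are defined near the closed unit bidisc and lie in a compact family of embeddings.
* $\chi_p(0,0)=p$, and $\chi_p(\cdot,0)$ lies in a leaf.
* The class $n_p(z)$ of $\partial_w\chi_p(z,0)$ in $N$ satisfies $|n_p(0)|=c$, and $|n_p(z)|\le\theta c$ for $|z|=1$.

To obtain the last property, note that $\log|n|$ is strictly superharmonic for any holomorphic frame $n$ along a leaf. Multiply $n$ by the exponential of a quadratic polynomial to remove the harmonic part of the 2-jet of $\log|n|$. Then $|n|$ has a nondegenerate maximum at $p$, and it remains to rescale.

Similarly, choose a compact family of target charts $\psi_p$, with $\psi_p(G(p))=0$, whose domains contain $G\chi_p(\overline{\mathbb D}\times0)$ well inside. Write formally
$$\psi_pG\chi_p=\sum_ka^p_k(z)w^k.$$
The $a_k^p$ are holomorphic. By smoothness and compactness, $A_k=\sup_p\sup_{|z|\le1}|a_k^p(z)|$ is finite for each $k$. Put $A(x)=\sum_{k\ge1}A_kx^k$.

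**Majorants.** Write $\ll$ for coefficientwise domination. By Cauchy's estimates, the Taylor series of $\psi_qG\chi_q$ at the origin is
$$\ll\frac{A_0z+A(w)}{1-z}.$$

Let $|\zeta|=1$ and $q=\chi_p(\zeta,0)$. The two components of $x\mapsto\chi_q^{-1}\chi_p(\zeta,x)$ are dominated by
$$Z(x)=\frac{Cx}{1-Cx},\qquad W(x)=\frac{\theta x}{1-Cx}.$$
The nonconstant part of $\psi_p\psi_q^{-1}$ sends series dominated by $y$ to series dominated by $\Phi(y)=Cy/(1-Cy)$.

Composing these bounds estimates $a_k^p(\zeta)$ on $|\zeta|=1$. The maximum principle then yields
$$A(x)\ll\Phi\!\left(\frac{A_0Z(x)+A(W(x))}{1-Z(x)}\right).$$
Terms of degree at most $n$ on the right involve only $A_0,\dots,A_n$. So the same domination holds with $A$ replaced on both sides by $s_n(x)=\sum_{k=1}^nA_kx^k$.

Fix $\theta'\in(\theta,1)$. There are then constants $x_1,\varepsilon,C_1>0$, independent of $n$, such that
$$0\le x\le x_1\ \text{ and }\ s_n(x)\le\varepsilon\quad\Longrightarrow\quad s_n(x)\le C_1\big(x+s_n(\theta'x)\big).$$

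Choose $m$ with $C_1\theta'^m\le\frac12$. Since $s_n(\theta'x)\le s_m(x)+\theta'^ms_n(x)$, the conclusion improves to $s_n(x)\le C_2x$, with $C_2$ independent of $n$. By continuity in $x$, this bound holds on the whole interval $[0,\min(x_1,\varepsilon/(2C_2))]$. Hence $A(x)$ has a positive radius of convergence.

**Extension.** The Taylor series of $G$ therefore converge with a uniform radius and a uniform bound at all points of $M$. Taylor's formula with integral remainder, along the curves $M\cap\{z=\text{const}\}$, shows that their sums agree with $G$ on $M$. These local extensions glue, because a real hypersurface is a uniqueness set for holomorphic maps. ∎

*Proof of Theorem 4.* Apply Proposition 6.1 to the map $p\mapsto T_p\mathcal F\in\mathbb P(TS)$. By uniqueness, the extension is again a section of $\mathbb P(TS)$. It thus defines a regular holomorphic foliation near $M$.

The slope of this foliation in a rational frame of $TS$ is a meromorphic function near $M$. It extends to $S$ by Lemma 2.1, which gives the required foliation of $S$.

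In $\mathbb P^2$, the normal bundle of a Levi foliation is a leafwise holomorphic quotient of the Griffiths-positive bundle $T\mathbb P^2$. So it has positive curvature along the leaves. A closed $C^\infty$ Levi-flat hypersurface would therefore be a compact union of leaves of a foliation of $\mathbb P^2$, disjoint from its singular set. This contradicts Corollary 3. ∎
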